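\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title[Fibrations and the Thurston norm ball]{Exponential growth for the number of fibrations of a hyperbolic 3-manifold, and the size of the Thurston norm ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed hyperbolic $3$-manifold has only finitely many fibrations of genus at most $g$, and an elementary argument bounds their number by a factorial function of $g$. We show that the largest possible number grows exponentially with $g$. The upper bound comes from an estimate for the number of cohomology classes of bounded Thurston norm, valid in every compact oriented $3$-manifold and sharp up to constants. The same estimate shows that some symmetric polytopes with even integral vertices are not dual Thurston norm balls. The proofs compare the Thurston norm with an $\ell^1$-norm on a graph in the thick part of the manifold.
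\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The ways in which a $3$-manifold fibers over the circle are organized by the Thurston norm $\|\cdot\|$ on its first cohomology \cite{Th1}. If $M$ is closed and hyperbolic, then a fibration of genus $g$ is recorded by a primitive integral class of norm $2g-2$, and there are finitely many such classes. No bound independent of both $M$ and $g$ is available. For example, Dunfield and Ramakrishnan \cite{DR} found a tower of covers in which the number of fibered faces tends to infinity. We study the function
\[
F(g)=\sup_M\,\#\{\text{fibered classes of $M$ with fiber of genus at most $g$}\},
\]
where $M$ runs over all closed oriented hyperbolic $3$-manifolds.

An elementary argument shows that $F(g)$ is finite. Nonzero integral classes have norm at least $2$, so distinct classes of norm at most $2g-2$ remain distinct modulo $2g-1$. If $M$ has a fiber of genus at most $g$, then $b_1(M)\le 2g+1$. Hence
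\[
F(g)\le (2g-1)^{2g+1}.
\]
A factorial bound of the same shape appears one dimension higher. Using work of Johnson \cite{Jo}, Salter \cite{Sa} bounds the number of surface bundle structures on a $4$-manifold of Euler characteristic $4d$ by $\sigma_0(d)(d+1)^{2d+6}$, where $\sigma_0$ counts divisors. He constructs examples with exponentially many structures, and asks for the true growth rate. Rivin \cite{Ri} raises the question of how many fibrations a space can have in several other settings. We have not seen the growth of $F(g)$ addressed in print.

The obstacle to improving the factorial bound is that little is known about the possible shapes of Thurston norm balls. The dual ball is a symmetric polytope whose vertices are lattice points that are congruent modulo $2$. Thurston showed that in rank two these are the only restrictions \cite{Th1}. Whether they suffice in higher rank is recorded as an open problem by Sane \cite{Sn}, who realizes a family of examples; see also the survey \cite{Ki}. These restrictions allow the norm $2\max_i|x_i|$ on $\Z^b$, which has about $b^b$ integral classes of norm at most $b$. Our main theorem says that fibrations are never this plentiful.

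\begin{thm}
\label{thm:main}
There is a constant $c>1$ such that
\[
c^{\,g}\le F(g)\le 10^{13(2g+1)}
\]
for all sufficiently large $g$. The upper bound holds for every $g\ge2$.
\end{thm}

The two inequalities come from the next two theorems. The first involves neither fibrations nor hyperbolicity. Throughout the paper, $K=10^{11}$.

\begin{thm}
\label{thm:count}
Let $M$ be a compact oriented $3$-manifold. Let $L\le H^1(M;\Z)$ be a subgroup of rank $b\ge1$ that contains no nonzero class of norm zero. Then for every $s\ge0$,
\[
\#\{x\in L:\|x\|\le s\}\le\Big(37\Big(1+\frac{Ks}{b}\Big)\Big)^{b}.
\]
Furthermore, the unit ball of the Thurston norm in $L\otimes\R$ has volume at most $(37K/b)^b$, where volume is normalized so that $L$ has covolume one.
\end{thm}

\begin{thm}
\label{thm:examples}
Every closed oriented hyperbolic $3$-manifold has a finite cover $M_0$ with the following property. There are constants $A,D>0$ and $n$-fold cyclic covers $M_n\to M_0$, $n\ge2$, such that $M_n$ has at least $(2^n-2)/(Dn^2)$ fibrations with a common fiber genus $g_n\le An$ and pairwise non-conjugate monodromies.

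Furthermore, $H^1(M_n;\Z)$ contains $n$ linearly independent classes of norm at most $A$.
\end{thm}

The last statement of Theorem \ref{thm:examples} shows that Theorem \ref{thm:count} is sharp apart from its constants. The volume estimate has the following consequence, which gives a negative answer to the realization question above.

\begin{cor}
\label{cor:polytope}
Let $M$ be a compact oriented $3$-manifold, and let $x_1,\dots,x_b\in H^1(M;\Z)$ be classes such that no nontrivial linear combination of them has norm zero. Then for some choice of signs,
\[
\|\pm x_1\pm\dots\pm x_b\|\ge \frac{b}{2\cdot10^{12}}.
\]
In particular, for $b>4\cdot10^{12}$, the cross-polytope with vertices $\pm2e_1,\dots,\pm2e_b\in\Z^b$ is not the dual Thurston norm ball of any compact oriented $3$-manifold.
\end{cor}

The idea behind Theorem \ref{thm:count} is as follows. In a hyperbolic manifold, a class of norm $s$ is carried by a surface of area $O(s)$. Such a surface crosses a fine net in the thick part only $O(s)$ times. The net may be arbitrarily large, but $b$ independent classes can be told apart on a subgraph of rank $b$, and this subgraph consists of at most $3b$ arcs. So each class is determined by at most $3b$ integers whose absolute values have sum $O(s)$.

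Several ingredients are borrowed. Bounding area by straightening simplices goes back to Gromov and Thurston \cite{Th2}. Comparisons between the Thurston norm and analytic norms were developed by Bergeron--\c{S}eng\"un--Venkatesh \cite{BSV} and Brock--Dunfield \cite{BD}, and Lemma \ref{lem:area} is a crude version of one of them. Nets in the thick part are a standard tool for counting manifolds \cite{Th2,BGLM}. Our norms on graphs are close relatives of the intersection norms of Cossarini--Dehornoy \cite{CD}. The examples in Theorem \ref{thm:examples} are obtained by making independent choices in many disjoint regions, as are Salter's examples in dimension four.

The paper is arranged as follows. Section \ref{sec:norm} collects the facts that we need about the Thurston norm, and Section \ref{sec:graphs} treats norms on graphs. In Section \ref{sec:thick} we construct a graph that controls the Thurston norm of a given manifold. Sections \ref{sec:count} and \ref{sec:examples} prove Theorems \ref{thm:count} and \ref{thm:examples}, respectively. Section \ref{sec:final} deduces Theorem \ref{thm:main} and lists what remains open.

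\section{The Thurston norm}
\label{sec:norm}

All $3$-manifolds are oriented. We call a compact $3$-manifold \emph{hyperbolic} if its interior has a complete hyperbolic metric of finite volume.

\begin{defn}[Thurston norm]
For a compact surface $S$, let $\chi_-(S)$ be the sum of $\max(0,-\chi(S_i))$ over its components $S_i$. For a compact $3$-manifold $M$ and $x\in H^1(M;\Z)$, let $\|x\|$ be the least value of $\chi_-(S)$ over properly embedded oriented surfaces $S$ dual to $x$.
\end{defn}

\begin{defn}[Fibered class]
A class in $H^1(M;\Z)$ is \emph{fibered} if it is induced by a fibration $M\to S^1$ with connected fiber.
\end{defn}

\begin{thm}\cite{Th1}
\label{thm:thurston}
The function $\|\cdot\|$ extends to a seminorm on $H^1(M;\R)$, which is a norm if $M$ is hyperbolic. If $x$ is a fibered class whose fiber $S$ has $\chi(S)<0$, then $\|x\|=-\chi(S)$.
\end{thm}

The \emph{dual ball} is the set of $z\in H_1(M;\R)$ with $x(z)\le\|x\|$ for all $x$. It is always considered together with the lattice $H_1(M;\Z)/\mathrm{torsion}$.

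To pass from general manifolds to hyperbolic ones, we use the following standard facts. On a disconnected manifold, the norm is the sum of the norms on the components.

\begin{prop}
\label{prop:cut}
Let $M$ be a compact $3$-manifold and let $x\in H^1(M;\R)$.
\begin{enumerate}
\item Cutting $M$ along an embedded sphere or a properly embedded disc, or capping a boundary sphere with a ball, does not change the norm of $x$.
\item Suppose that $M$ is irreducible with nonempty incompressible boundary and is not a ball. Let $r\colon DM\to M$ be the folding map from the double. Then $DM$ is irreducible and $\|r^*x\|=2\|x\|$.
\item Suppose that $M$ is closed and irreducible. Then $M$ can be cut along disjoint incompressible tori into pieces $M_i$, each hyperbolic or Seifert fibered, and $\|x\|=\sum_i\|x|_{M_i}\|$.
\item If $M$ is Seifert fibered, then there is a loop $\gamma$ in $M$, independent of $x$, such that $\|x\|=|x(\gamma)|$.
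\end{enumerate}
\end{prop}

\begin{proof}
It is enough to consider integral classes.

(1) A surface can be made disjoint from the sphere or disc by surgery along innermost circles and outermost arcs, and this does not increase $\chi_-$. Conversely, a surface in the cut manifold can be moved off the new balls or discs. Its class in $M$ then differs from $x$ by a multiple of the class of the sphere or disc, which has norm zero. Capping a boundary sphere is treated in the same way.

(2) Irreducibility follows from an innermost disc argument. Doubling a surface gives $\|r^*x\|\le2\|x\|$. Conversely, take an incompressible norm-minimizing surface in $DM$ without sphere components. Isotope it to meet $\partial M$ in curves that are essential in both surfaces. Its two halves have no disc components and are both dual to $x$, so $\|r^*x\|\ge2\|x\|$.

(3) The decomposition is the geometrization theorem; see \cite{AFW}. The formula is \cite[Proposition 3.5]{EN}.

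(4) An integral class that vanishes on a regular fiber is pulled back from the base. It is therefore dual to a union of vertical tori and annuli, and has norm zero. So the seminorm vanishes on a subspace of codimension at most one, and equals $|\lambda|$ for a linear functional $\lambda$. Since $\lambda$ takes integer values on integral classes, it is evaluation on a loop.
\end{proof}

\section{Norms on graphs}
\label{sec:graphs}

Graphs are finite and may be disconnected. Loops and multiple edges are allowed, and every edge carries a fixed orientation.

\begin{defn}[Graph norm]
For a graph $\Gamma$ and $y\in H^1(\Gamma;\R)$, let $|y|_\Gamma$ be the minimum of $\sum_e|u(e)|$ over the real cellular $1$-cochains $u$ that represent $y$.
\end{defn}

This is a quotient of an $\ell^1$-norm, so by duality
\begin{equation}
\label{eq:dual}
|y|_\Gamma=\max\{y(z): z\text{ is a real $1$-cycle with }|z(e)|\le1\text{ for all }e\}.
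\end{equation}
The graph norm is additive under disjoint unions, and it does not increase under restriction to a subgraph.

\begin{lem}
\label{lem:subgraph}
Let $W\subset H^1(\Gamma;\R)$ be a subspace of dimension $b$. Then $\Gamma$ has a subgraph $\Gamma'$ with $b_1(\Gamma')=b$ such that restriction maps $W$ isomorphically onto $H^1(\Gamma';\R)$.
\end{lem}

\begin{proof}
Fix a spanning forest. The fundamental cycles of the remaining edges give coordinates on $H^1(\Gamma;\R)$, and some $b$ of these restrict to coordinates on $W$. Let $\Gamma'$ be the forest together with the corresponding $b$ edges.
\end{proof}

Call a subset of $H^1(\Gamma;\R)$ a \emph{unimodular cross-polytope} if it is the convex hull of $\pm y_1,\dots,\pm y_b$ for a $\Z$-basis $y_1,\dots,y_b$ of $H^1(\Gamma;\Z)$.

\begin{lem}
\label{lem:cover}
If $b_1(\Gamma)=b\ge1$, then the unit ball of $|\cdot|_\Gamma$ is covered by at most $\binom{3b}{b}$ unimodular cross-polytopes.
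\end{lem}

\begin{proof}
Write $[e]$ for the class of the cochain that is $1$ on the edge $e$ and $0$ elsewhere. A bridge has class zero. Two edges that meet at a vertex of valence two have the same class up to sign. So we may delete all bridges and isolated vertices, and then suppress vertices of valence two, without changing $H^1$ or its norm. Each remaining component is a single loop or has all valences at least three. A component of the second kind with first Betti number $k$ has at most $3k-3$ edges. Thus we may assume that $\Gamma$ has at most $3b$ edges.

Let $|y|_\Gamma\le1$. Among the cochains that represent $y$ and minimize $\sum_e|u(e)|$, choose one with minimal support. We claim that the classes of the edges in its support are linearly independent. Otherwise there is a nonzero coboundary $v$ supported on these edges. The function $t\mapsto\sum_e|u(e)+tv(e)|$ is affine on the largest interval about $0$ on which no term changes sign. It is minimal at $t=0$, so it is constant on that interval. At a finite endpoint of the interval the support is smaller, a contradiction.

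Extend the support to a set $E$ of $b$ edges whose classes form a basis of $H^1(\Gamma;\R)$. No nonzero coboundary is supported on $E$, so removing $E$ does not increase the number of components. Hence the complement of $E$ is a spanning forest, and the classes $[e]$, $e\in E$, form a $\Z$-basis of $H^1(\Gamma;\Z)$. The class $y$ lies in the cross-polytope of this basis. There are at most $\binom{3b}{b}$ possibilities for $E$.
\end{proof}

\section{Constructing graphs that control the Thurston norm}
\label{sec:thick}

\begin{defn}[Controlling graph]
A map $\iota\colon\Gamma\to M$ from a graph \emph{controls the Thurston norm with constant $C$} if, for every $x\in H^1(M;\R)$,
\begin{enumerate}
\item[(a)] $|\iota^*x|_\Gamma\le C\|x\|$, and
\item[(b)] $\iota^*x=0$ implies $\|x\|=0$.
\end{enumerate}
\end{defn}

Nothing is required of the size of $\Gamma$. The point of this section is that $C$ can be chosen independently of $M$.

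\subsection{Hyperbolic manifolds}
Let $N$ be a complete oriented hyperbolic $3$-manifold of finite volume. The Thurston norm of $N$ is that of its compact core. For a $2$-form $\beta$, write $|\beta|_\infty$ for the supremum of its pointwise norm.

\begin{lem}
\label{lem:area}
Let $\beta$ be a compactly supported closed $2$-form on $N$, and let $\omega$ be a closed $1$-form with class $x$. Then
\[
\Big|\int_N\omega\wedge\beta\Big|\le5\pi\,|\beta|_\infty\,\|x\|.
\]
\end{lem}

\begin{proof}
By homogeneity and continuity we may assume that $x$ is integral. Remove horoball neighborhoods of the cusps, so small that their closures miss the support of $\beta$. In the resulting compact manifold, choose a surface $S$ dual to $x$ with $\chi_-(S)=\|x\|$. Since $\|\cdot\|$ is a norm, components of $S$ with $\chi\ge0$ represent zero and can be discarded. By Poincar\'e duality, $\int_N\omega\wedge\beta=\pm\int_S\beta$.

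A closed component of $S$ has a one-vertex triangulation with $2-2\chi\le3|\chi|$ triangles. A component with $k\ge1$ boundary circles has a triangulation with one vertex on each of them and no other vertices. This has $k-2\chi$ triangles, and $k-2\chi\le5|\chi|$ because $k\le2-\chi$. So $S$ is made of at most $5\|x\|$ triangles.

Straighten these triangles by the geodesic homotopy that fixes their vertices. Horoballs are convex, so $\partial S$ remains in the closed cusp neighborhoods throughout the homotopy, and there $\beta=0$. By Stokes' theorem, $\int_S\beta$ does not change. Each straight triangle has area at most $\pi$, and the inequality follows.
\end{proof}

Let $N_{\mathrm{thick}}$ be the set of points at which the injectivity radius is at least $0.05$. Meyerhoff \cite{Me1} showed that $0.104$ is a Margulis constant for oriented hyperbolic $3$-manifolds. So $N_{\mathrm{thick}}$ is compact, and its complement is a disjoint union of cusps and tubes about closed geodesics; see \cite{BP}. Every loop in $N$ can be pushed off the cores of the tubes, and is therefore freely homotopic into $N_{\mathrm{thick}}$.

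\begin{prop}
\label{prop:hyp}
There is a map $\iota\colon\Gamma\to N$ that controls the Thurston norm with constant $K/2$.
\end{prop}

\begin{proof}
Put $r=0.01$. Let $V$ be a maximal subset of $N_{\mathrm{thick}}$ whose points are at mutual distance at least $r$. For $p\in V$, the ball $B(p,4r)$ is isometric to a ball in $\mathbb{H}^3$. Let $\Gamma$ have vertex set $V$, with an edge joining each pair of distinct points at distance at most $3r$. Let $\iota$ map this edge to the shortest geodesic between them.

Divide a loop in $N_{\mathrm{thick}}$ into arcs of length at most $r$, and move each division point to a point of $V$ at distance less than $r$. Consecutive points of $V$ obtained in this way are equal or adjacent in $\Gamma$. Each of the resulting quadrilaterals lies in a ball $B(p,4r)$, so the loop is homotopic to the image of an edge path. Therefore $H_1(\Gamma)\to H_1(N)$ is onto. It follows that $\iota^*$ is injective, which proves (b).

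To prove (a), we spread each cycle in $\Gamma$ into a closed $2$-form of bounded size. A ball of radius $r$ in $\mathbb{H}^3$ has volume greater than $4r^3$. So there is a smooth, nonnegative, radial density of total mass one that is compactly supported in this ball and bounded by $1/(4r^3)$. For $p\in V$, let $\mu_p$ be the $3$-form given by this density, centered at $p$.

Let $e$ be an edge from $p$ to $q$, and identify $B(p,4r)$ with a ball in $\mathbb{H}^3$. Let $X$ be the Killing field whose flow $\tau_t$ translates along the geodesic through $p$ and $q$, with $\tau_1(p)=q$. Put
\[
\mu_t=(\tau_t)_*\mu_p,\qquad \alpha_e=\int_0^1 i_X\mu_t\,dt.
\]
The form $\alpha_e$ is compactly supported within distance $r$ of the segment from $p$ to $q$. In particular it is supported in $B(p,4r)$, and it extends by zero to $N$. Cartan's formula gives $\frac{d}{dt}\mu_t=-d(i_X\mu_t)$, so
\begin{equation}
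\label{eq:dalpha}
d\alpha_e=\mu_p-\mu_q.
\end{equation}
On the support of $\alpha_e$ we have $|X|\le3r\cosh r<3.2r$. Hence $|\alpha_e|_\infty\le0.8\,r^{-2}=8\cdot10^3$.

If a point $y$ lies in the support of $\alpha_e$, then both ends of $e$ lie within $4r$ of $y$. The balls of radius $r/2$ about the points of $V$ are disjoint and embedded. So the number of points of $V$ within $4r$ of $y$ is at most
\[
\frac{\vol\,B_{\mathbb{H}^3}(4.5r)}{\vol\,B_{\mathbb{H}^3}(r/2)}<730.
\]
Thus $y$ lies in the supports of fewer than $730^2/2<2.7\cdot10^5$ of the forms $\alpha_e$.

Now let $z$ be a real $1$-cycle in $\Gamma$ with $|z(e)|\le1$ for all $e$, and put
\[
\beta_z=\sum_e z(e)\,\alpha_e.
\]
This form is compactly supported. It is closed by \eqref{eq:dalpha}, and $|\beta_z|_\infty\le2.2\cdot10^9$.

Let $\omega$ be a closed $1$-form with class $x$. For $p\in V$, put $m(p)=\int(f-f(p))\mu_p$, where $f$ is any primitive of $\omega$ on $B(p,r)$. For an edge $e$ from $p$ to $q$, write $\omega=df$ on $B(p,4r)$. Integration by parts and \eqref{eq:dalpha} give
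\[
\int_N\omega\wedge\alpha_e=\int f\mu_q-\int f\mu_p=\int_{\iota(e)}\omega+m(q)-m(p).
\]
Multiply by $z(e)$ and sum over $e$. The terms involving $m$ cancel because $z$ is a cycle. By Lemma \ref{lem:area},
\[
(\iota^*x)(z)=\int_N\omega\wedge\beta_z\le5\pi\cdot2.2\cdot10^9\,\|x\|\le\frac K2\,\|x\|.
\]
Now (a) follows from \eqref{eq:dual}.
\end{proof}

\subsection{General manifolds}

\begin{prop}
\label{prop:general}
For every compact $3$-manifold $M$, there is a map $\iota\colon\Gamma\to M$ that controls the Thurston norm with constant $K$.
\end{prop}

\begin{proof}
First let $M$ be closed and irreducible, and cut it as in Proposition \ref{prop:cut}(3). For each hyperbolic piece, take the graph from Proposition \ref{prop:hyp}. For each Seifert piece, take a graph with one vertex and one edge, mapped to the loop from Proposition \ref{prop:cut}(4). Both the graph norm and the Thurston norm are additive over the pieces. So the disjoint union of these graphs controls the norm of $M$ with constant $K/2$.

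Next let $M$ be as in Proposition \ref{prop:cut}(2). Apply the previous case to $DM$ and compose with the folding map. This controls the norm of $M$ with constant $K$.

Finally, by the prime decomposition theorem and the loop theorem, finitely many of the operations in Proposition \ref{prop:cut}(1) turn any $M$ into a disjoint union of manifolds of these two kinds. Take the disjoint union of their graphs, and push it off the capping balls so that it maps to $M$. The operations preserve the norm, so (a) and (b) hold in $M$.
\end{proof}

\section{Classes of bounded Thurston norm}
\label{sec:count}

\begin{named}{Theorem \ref{thm:count}}
Let $M$ be a compact oriented $3$-manifold. Let $L\le H^1(M;\Z)$ be a subgroup of rank $b\ge1$ that contains no nonzero class of norm zero. Then for every $s\ge0$,
\[
\#\{x\in L:\|x\|\le s\}\le\Big(37\Big(1+\frac{Ks}{b}\Big)\Big)^{b}.
\]
Furthermore, the unit ball of the Thurston norm in $L\otimes\R$ has volume at most $(37K/b)^b$, where volume is normalized so that $L$ has covolume one.
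\end{named}

\begin{proof}
Take $\iota\colon\Gamma\to M$ from Proposition \ref{prop:general}. By (b), the map $\iota^*$ is injective on $L$. It is an integral map, so it is also injective on $L\otimes\R$. Apply Lemma \ref{lem:subgraph} to $W=\iota^*(L\otimes\R)$. We obtain a graph $\Gamma'$ with $b_1(\Gamma')=b$ and a linear isomorphism
\[
j\colon L\otimes\R\to H^1(\Gamma';\R)
\]
such that $j(L)\subset H^1(\Gamma';\Z)$ and $|j(x)|_{\Gamma'}\le K\|x\|$.

By Lemma \ref{lem:cover}, $j$ maps the ball of radius $s$ into a union of at most $\binom{3b}{b}\le(27/4)^b$ unimodular cross-polytopes, each dilated by $Ks$. Each dilate contains as many lattice points as there are vectors in $\Z^b$ of $\ell^1$-norm at most $Ks$. This number is at most
\[
2^b\binom{b+\lfloor Ks\rfloor}{b}\le\Big(2e\Big(1+\frac{Ks}{b}\Big)\Big)^b.
\]
Since $27e/2<37$, the first estimate follows.

For the second, take $s=1$ and normalize volume so that $H^1(\Gamma';\Z)$ has covolume one. Each dilate has volume $(2K)^b/b!\le(2eK/b)^b$, so the image of the unit ball has volume at most $(37K/b)^b$. The sublattice $j(L)$ has covolume at least one. Normalizing by $L$ instead can therefore only decrease the volume.
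\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:polytope}]
Let $L$ be generated by $x_1,\dots,x_b$, and let $t$ be the largest of the numbers $\|\pm x_1\pm\dots\pm x_b\|$. By convexity, the ball of radius $t$ in $L\otimes\R$ contains the cube with these vertices, which has volume $2^b$. Theorem \ref{thm:count} gives $2^b\le t^b(37K/b)^b$. Hence $t\ge2b/(37K)\ge b/(2\cdot10^{12})$.

Suppose that the dual ball of $M$ is the cross-polytope with vertices $\pm2e_i$, and let $x_1,\dots,x_b$ be the basis dual to $e_1,\dots,e_b$. Then $\|\sum a_ix_i\|=2\max_i|a_i|$. So $t=2$, which forces $b\le4\cdot10^{12}$.
\end{proof}

\section{Hyperbolic 3-manifolds that fiber in many ways}
\label{sec:examples}

We use Agol's theorem \cite{Ag} that a closed hyperbolic $3$-manifold has a finite cover that fibers over the circle, and a finite cover whose fundamental group surjects onto the free group of rank two. Both properties pass to further finite covers.

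\begin{named}{Theorem \ref{thm:examples}}
Every closed oriented hyperbolic $3$-manifold has a finite cover $M_0$ with the following property. There are constants $A,D>0$ and $n$-fold cyclic covers $M_n\to M_0$, $n\ge2$, such that $M_n$ has at least $(2^n-2)/(Dn^2)$ fibrations with a common fiber genus $g_n\le An$ and pairwise non-conjugate monodromies.

Furthermore, $H^1(M_n;\Z)$ contains $n$ linearly independent classes of norm at most $A$.
\end{named}

\begin{proof}
Choose a finite cover $M_0$ with both properties. Let $R$ be a rose with petals $a$ and $a'$, and let $f\colon M_0\to R$ be surjective on fundamental groups. After a homotopy, $f$ collapses disjoint product neighborhoods of two closed surfaces $S$ and $S'$ onto $a$ and $a'$, and maps everything else to the vertex. Let $\sigma$ be the pullback of a bump $1$-form of integral one on the interior of $a'$. Choose a based loop $\gamma$ in $M_0$ with $f(\gamma)\simeq a'$.

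Since $M_0$ fibers, it carries a nowhere vanishing closed $1$-form $\eta$ with integer periods. Replacing $\eta$ by a positive integer multiple, we may assume that $|\eta|>|\sigma|$ at every point. Put
\[
m=\int_\gamma\eta,\qquad A=\|[\eta]\|+\chi_-(S')\ge2.
\]

Let $R_n\to R$ be the cyclic cover in which $a$ unwraps to a cycle of length $n$, with a copy of $a'$ at each vertex. Let $p\colon M_n\to M_0$ be its pullback under $f$. This cover is connected because $f$ is surjective on fundamental groups. We have $p^*\sigma=\sigma_1+\dots+\sigma_n$, where $\sigma_i$ comes from the $i$th copy of $a'$, and the forms $\sigma_i$ have disjoint supports. The loop $\gamma$ has closed lifts $\gamma_1,\dots,\gamma_n$ with $\int_{\gamma_j}\sigma_i=\delta_{ij}$. Thus the classes $[\sigma_i]$ are linearly independent. Each is dual to a copy of $S'$, so it has norm at most $A$. This proves the last statement.

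For every nonempty proper subset $I\subset\{1,\dots,n\}$, put
\[
\omega_I=p^*\eta+\sum_{i\in I}\sigma_i.
\]
At each point, $\omega_I$ agrees with the pullback of $\eta$ or of $\eta+\sigma$, so it vanishes nowhere. It is closed and has integer periods, so integrating it gives a fibration $M_n\to\R/\Z$. Its period on $\gamma_j$ is $m+1$ for $j\in I$ and $m$ for $j\notin I$. Consequently the $2^n-2$ classes $[\omega_I]$ are distinct. They are also primitive, so the fibers are connected. By Theorem \ref{thm:thurston}, the genus $g_I$ of the fiber satisfies
\[
2g_I-2=\|[\omega_I]\|\le n\,\|[\eta]\|+n\,\chi_-(S')=An.
\]
In particular $g_I\le An$, and at least $(2^n-2)/(An)$ of these fibrations have the same genus.

If two of them have conjugate monodromies, then a self-homeomorphism of $M_n$ carries one class to the other. By Mostow rigidity \cite{BP}, an isometry does so as well. The volumes of hyperbolic $3$-orbifolds are bounded below by a positive constant \cite{Me2}, and $\vol(M_n)=n\,\vol(M_0)$. So the isometry group of $M_n$ has order at most $D'n$, with $D'$ independent of $n$. The theorem follows with $D=AD'$.
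\end{proof}

Let $L_n$ be generated by the classes $[\sigma_i]$. Then $\|\sum a_i[\sigma_i]\|\le A\sum|a_i|$. So $L_n$ contains at least
\[
\binom{n+\lfloor s/A\rfloor}{n}\ge\Big(1+\frac{\lfloor s/A\rfloor}{n}\Big)^n
\]
classes of norm at most $s$, and its unit ball has volume at least $(2/(An))^n$. Both estimates in Theorem \ref{thm:count} are thus of the right form.

\section{The growth rate and further questions}
\label{sec:final}

It remains to combine the two bounds.

\begin{named}{Theorem \ref{thm:main}}
There is a constant $c>1$ such that
\[
c^{\,g}\le F(g)\le 10^{13(2g+1)}
\]
for all sufficiently large $g$. The upper bound holds for every $g\ge2$.
\end{named}

\begin{proof}
Let $M$ be a closed hyperbolic $3$-manifold with a fiber of genus at most $g$. Then $1\le b_1(M)\le2g+1$, and every class that we are counting has norm at most $2g-2$. Apply Theorem \ref{thm:count} with $L=H^1(M;\Z)$ and $s=2g-2$. For fixed $s$ the bound increases with $b$, so the number of these classes is at most
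\[
\big(37(1+K)\big)^{2g+1}<10^{13(2g+1)}.
\]
For the lower bound, apply Theorem \ref{thm:examples} to any closed hyperbolic $3$-manifold, and take $n=\lfloor g/A\rfloor$. This gives $F(g)\ge(2^n-2)/(Dn^2)$. If $1<c<2^{1/A}$, this exceeds $c^g$ for all large $g$.
\end{proof}

The proof of the upper bound applies equally to cusped manifolds. A hyperbolic $3$-manifold of finite volume has at most $10^{13(n+3)}$ fibered classes whose fiber satisfies $|\chi|\le n$, since one such fiber forces $b_1\le n+3$.

We have determined the order of growth of $\log F(g)$, but not its constant. Does $F(g)^{1/g}$ converge, and to what limit? Our value of $K$ comes from a crude packing estimate, and is surely far too large.

For the same reason, Corollary \ref{cor:polytope} only applies in very high rank. What is the least rank in which symmetry and parity fail to characterize dual Thurston norm balls? The corollary also says nothing about polytopes up to scale. It rules out the cross-polytope with vertices $\pm2ke_i$ when $b>4\cdot10^{12}k$, but not when $k$ is large compared with $b$. We do not know whether every symmetric lattice polytope has a positive multiple that is a dual Thurston norm ball.

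\end{document}
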